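# The Drossel–Schwabl forest fire beyond the critical time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the planar forest fire process with lightning rate $\zeta\to0$, in which burnt trees grow back. On the square and triangular lattices we find a time $T>t_c$ such that, in the full plane, the origin burns by time $T$ with probability at most $C(\log 1/\zeta)^{-c}$. This answers a question of van den Berg and Brouwer. We also determine the box sizes for which the burning probability does not vanish. They are exactly the exceptional scales that van den Berg and Nolin found for the process without recovery.

## 1. Introduction

We work on the square lattice $\mathbb Z^2$, or on the triangular lattice drawn as $\mathbb Z^2$ with one family of diagonals. Let $B_r(z)$ be the ball of radius $r$ for the sup norm. Put $B_r=B_r(0)$ and $A(r,R)=B_R\setminus B_r$.

Each site carries independent Poisson clocks: *births* at rate $1$ and *ignitions* at rate $\zeta$. A *forest* on a set of sites $D$ is a sitewise càdlàg process $\sigma_t\subset D$, with $\sigma_0=\emptyset$, that changes only as follows.

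- At a birth at $x\in D$, the site $x$ becomes occupied.
- At an ignition at time $u$ and site $v$, the cluster of $v$ in $\sigma_{u-}$ becomes vacant. We call this cluster a *fire*.

This is the Drossel–Schwabl process. In the variant *without recovery*, burnt sites stay vacant forever. For finite $D$ the forest is unique. Dürre [D] constructed a forest on all of $\mathbb Z^2$. Our bounds hold for all forests at once, so we do not need uniqueness.

Let $\omega_t$ be the set of sites with a birth by time $t$. It is Bernoulli percolation, critical at a time $t_c$. Let $\pi_1,\pi_4$ be the critical one-arm and four-arm probabilities. The *exceptional scales* are
$$m_0=1,\qquad m_{k+1}^2=\zeta^{-1}m_k^2\,\pi_4(m_k)/\pi_1(m_k).$$
Thus $m_1=\zeta^{-1/2}$. On the triangular lattice, $m_k=\zeta^{-\frac{48}{55}(1-(41/96)^k)+o(1)}$.

### Previous results

- Van den Berg and Brouwer [BB, Open Problem 1.1] asked whether, on $\mathbb Z^2$ and for every $t>t_c$,
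$$\limsup_{\zeta\to0}\limsup_{n\to\infty}\mathbb P(0\text{ burns by time }t\text{ in }B_n)>0.$$
Their work and that of Kiss, Manolescu and Sidoravicius [KMS] give a $t>t_c$ for which the lower limit of the probability of a fire in any fixed box is at most $1/2$.
- Van den Berg and Nolin [BN1] treated the triangular lattice **without recovery**. For fixed $k$, the burning probability in $B_M$ stays positive if $M\asymp m_k$, and vanishes if $m_k\ll M\ll m_{k+1}$. They left the case with recovery open.
- Lam and Nolin [LN] counted the burnt clusters around the origin up to scale $\zeta^{-48/55+o(1)}$, again on the triangular lattice and without recovery.
- Building on [BKN], van den Berg and Nolin [BN2] handled recoveries in a different model on the triangular lattice, where clusters burn on reaching size $N$. There the probability of burning by some time after $t_c$ tends to $0$. They pose the Drossel–Schwabl case as their Question 3.

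### New results

Write $\Lambda=\log(1/\zeta)$ and $k_*=\lfloor c_0\log\Lambda\rfloor$, where $c_0>0$ is a small constant. An upper bound on the probability of a statement about "some forest" means that the statement implies an event of the clocks satisfying that bound.

**Theorem 1.** *On either lattice there are $T>t_c$ and $c,C>0$ such that the following hold for the process with recovery.*

**(A)** *For small $\zeta$ and $1\le k\le k_*$,*
$$\mathbb P\big(0\text{ burns by time }T\text{ in some forest with }D\supset B_{m_k}\big)\le Ce^{-ck}.$$

**(B)** *For small $\zeta$, $0\le k<k_*$ and $K\ge1$,*
$$\mathbb P\big(0\text{ burns by time }T\text{ in some forest with }B_{Km_k}\subset D\subset B_{m_{k+1}/K}\big)\le C\min(K,\Lambda)^{-c}.$$

**(C)** *For fixed $k\ge1$, $K\ge1$ and $t_c<t'<t''\le T$,*
$$\liminf_{\zeta\to0}\mathbb P\big(0\text{ burns during }(t',t'')\text{ in every forest with }B_{m_k/K}\subset D\subset B_{Km_k}\big)>0.$$

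*Without recovery, the same holds for every $T\in(t_c,\infty)$, with constants depending on $T$.*

**Corollary 2.** *In the full plane, and in every domain containing $B_{\zeta^{-C}}$,*
$$\mathbb P(0\text{ burns by time }T)\le C\,(\log 1/\zeta)^{-c}.$$
*For $M=M(\zeta)\in[1,\infty]$ and $t\in(t_c,T]$, the probability that $0$ burns by time $t$ in $B_M$ tends to $0$ if and only if $|\log(M/m_k)|\to\infty$ for every $k\ge1$.*

So Open Problem 1.1 of [BB] has a negative answer, and Question 3 of [BN2] is settled. The dichotomy of [BN1] extends to recoveries, to the square lattice, and to all box sizes. We do not identify the optimal exponent $c$, and with recovery we claim nothing after time $T$.

### Method

There are three new ingredients.

1. As in [BN1], early fires are compared with independent holes. We delete the holes *in increasing order of size*. This avoids the analysis of large holes and the exact exponents needed there.
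2. A path can cross a burnt circuit only if three consecutive sites have new births. At every scale except $m_1$, such triples are rare enough, over the relevant time, to be treated as holes. At scale $m_1$ we use [KMS].
3. At each scale there is an event of positive probability which moves the fires away from the next exceptional time, whatever happens outside. These events are independent, so a renewal argument applies.

## 2. Percolation input

Paths are self-avoiding. Circuits surround the origin unless another centre is indicated. A path *crosses* $A(r,R)$ if it joins $B_r$ to $B_R^c$. An *arm of length $r$* from $v$ is an open path from $v$ to distance at least $r$. Let $\theta(t)=\mathbb P(0\leftrightarrow\infty\text{ in }\omega_t)$. Radii are rounded where necessary.

Let $\mathrm{Arm}(z;r,R)$ be the event that the configuration restricted to $\{r\le\|x-z\|\le R\}$ has two distinct open clusters joining the two boundaries. By duality this is the alternating four-arm event. If $r\ge R$, it is the sure event. Let $\pi_4(r,R)$ be its critical probability, and define $\pi_1(r,R)$ likewise with one cluster. Put $\pi_i(R)=\pi_i(1,R)$.

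We use the following known facts, valid on both lattices.

**(P1) Critical estimates** ([K], [N], and [KMS, §4] for site percolation on $\mathbb Z^2$). The RSW bounds hold. Both $\pi_i$ are quasi-multiplicative, and change by bounded factors when the radii do. For some $b\in(0,1)$ and all $1\le r\le R$,
$$c\,\frac rR\le\pi_1(r,R)\le C\Big(\frac rR\Big)^b,\qquad c\Big(\frac rR\Big)^{2-b}\le\pi_4(r,R)\le\pi_1(r,R)^2 .$$
A box $B_r(x)\subset B_{R/2}$ is pivotal for the left–right crossing of $B_R$ with probability at least $c\pi_4(r,R)$.

**(P2) Slow recovery** ([KMS, Corollary 5]; for the triangular lattice see Remark 2 there and [BN1, §8]). There are $\delta,c>0$ such that the following holds for all large $n$. Let $\omega$ be critical and let $\xi$ be an independent Bernoulli($\delta$) set. In a square annulus with radii $n$ and $2n$, let $S$ be the union of the clusters of the restriction of $\omega$ that contain a circuit. With probability at least $c$, the set $(\omega\setminus S)\cup\xi$ does not cross this annulus.

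Here the annulus is square in the standard embedding. In our coordinates it lies in $A(n/C,Cn)$. With recovery, we fix $T$ by $1-e^{-(T-t_c)}=\delta$. Without recovery, $T>t_c$ is arbitrary.

For $\ell\ge1$ put
$$\varepsilon(\ell)=\kappa\int_\ell^\infty\frac{dx}{x^3\pi_4(x)},\qquad t(\ell)=t_c+\varepsilon(\ell),\qquad h(\ell)=\frac{\pi_1(\ell)}{\ell^2\pi_4(\ell)},$$
where $\kappa$ is chosen so that $t(1)=T$. A scale $\ell<1$ is always read as $\ell=1$. The function $t(\ell)$ is continuous and decreasing, and by (P1)
$$\varepsilon(\ell)\asymp\varepsilon(\ell)-\varepsilon(2\ell)\asymp\frac1{\ell^2\pi_4(\ell)},\qquad h\asymp\varepsilon\,\pi_1 .$$

**(P3) Near-critical estimates** ([K], [N]). The correlation length at time $t_c\pm\varepsilon(\ell)$ is of order $\ell$. We use this in the following forms.

1. In $\omega_{t(\ell)}$, a crossing of $A(r,R)$ has probability at most $C\pi_1(r,R)$ if $R\le\ell$. An arm of length $R\in[\ell,\infty]$ has probability $\asymp\pi_1(\ell)$.
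2. With probability at least $1-Ce^{-cr/\ell}$, the set $\omega_{t(\ell)}$ contains a circuit in $A(r,2r)$ and a path from $B_r$ to infinity.
3. If $u\le t_c-\varepsilon(\ell)$ and $R\ge\ell$, an $\omega_u$-arm of length $R$ has probability at most $C\pi_1(\ell)e^{-cR/\ell}$.
4. For $t\in[t_c,T]$, $\mathbb P(\omega_t\in\mathrm{Arm}(0;r,R))\le C\pi_4(r,R)$. Beyond the correlation length this follows from the exponential decay of closed arms.

Item 1 and the mean-field bound $\theta(t)\ge c(t-t_c)$ [Gr] give
$$h(\ell)\ge c\,\varepsilon(\ell)^2. \tag{1}$$

We also need a version of Garban's multi-scale inequality [G]; see also [BN3]. The proof follows his method.

**Lemma 3.** $\pi_4(r,R)\le C\,(r/R)\,\pi_1(r,R)^{1/2}$ *for $1\le r\le R$.*

*Proof.* We may assume $R\ge100r$. At criticality, let $f$ be the indicator of a left–right crossing of $B_R$. Take $N\asymp(R/r)^2$ disjoint boxes $Q_i=B_{4r}(x_i)\subset B_{R/2}$.

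Let $O_i$ be the event of an open circuit around $B_r(x_i)$ in $Q_i\setminus B_r(x_i)$. Let $O_i^*$ be the event of a closed circuit of the matching lattice there. By RSW,
$$g_i=\mathbf 1_{O_i}/\mathbb P(O_i)-\mathbf 1_{O_i^*}/\mathbb P(O_i^*)$$
is bounded, and it has mean zero. Conditioning on the innermost circuit gives
$$\mathbb E[f\mid O_i]\ge\mathbb E f(\omega\cup B_r(x_i)),\qquad \mathbb E[f\mid O_i^*]\le\mathbb E f(\omega\setminus B_r(x_i)).$$
Hence $\mathbb E[fg_i]\ge c\pi_4(r,R)$.

Determine $f$ by exploring the clusters of the left side. Reveal all of $Q_i$ when one of its sites is first needed, and let $I_i$ indicate that this happens. Then $\mathbb EI_i\le C\pi_1(r,R)$. An unrevealed box has its original law. So $\mathbb E[fg_i]=\mathbb E[fg_iI_i]$, and the variables $g_iI_i$ are orthogonal. Cauchy–Schwarz gives $N\pi_4(r,R)\le C\sqrt{N\pi_1(r,R)}$. ∎

From (P1) and Lemma 3 we get, for $1\le r\le R$,
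$$c\,\frac rR\le\frac{\varepsilon(R)}{\varepsilon(r)}\le C\Big(\frac rR\Big)^b,\qquad c\Big(\frac rR\Big)^{2-b}\le\frac{h(R)}{h(r)}\le C\Big(\frac rR\Big)^b,\qquad h(r)\pi_4(r,R)\le Ch(R). \tag{2}$$

## 3. Stability under holes

Let $\omega$ have the law of $\omega_t$, with $t\in[t_c,T]$. Let $\mathcal H$ be an independent random family of boxes $B_s(v)$, called *holes*, with $s\in\{1,2,4,\dots\}$ and $v\in B_n$. Assume that the event $\{B_s(v)\in\mathcal H\}$ has probability at most $\mu(s)$. Assume also that it is determined by $(Y_x)_{x\in B_1(v)}$, for some independent variables $Y_x$.

For $\mathcal U\subset\mathcal H$, let $\omega^{\mathcal U}$ be $\omega$ with the sites of the boxes in $\mathcal U$ deleted. Put
$$\Delta=n^2\sum_s\mu(s)\pi_4(s,n).$$

**Lemma 4.** *For all positive integers $r,R$ and all sites $z$:*

- (a) $\mathbb P(\omega\text{ has a circuit in }A(2r,R/2),\ \omega^{\mathcal H}\text{ has none in }A(r,R))\le C\Delta$;
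- (b) $\mathbb P(B_r\leftrightarrow\infty\text{ in }\omega,\ B_{4r}\not\leftrightarrow\infty\text{ in }\omega^{\mathcal H})\le C\Delta$;
- (c) $\mathbb P(z\leftrightarrow\infty\text{ in }\omega\text{ but not in }\omega^{\mathcal H})\le C\Delta\,\theta(t)$.

The induction in Step 3 below is modelled on [GPS, Lemma 8.4] and [BN1, §4].

*Proof.* We may assume that $\Delta$ is small. In particular $\mathcal H$ is a.s. finite. By (P1), for every $z$,
$$\sum_s\sum_{v\in B_n}\mu(s)\pi_4(s,\|v-z\|)\le C\Delta. \tag{3}$$

Call $B_s(v)$ *small for $z$* if $\|v-z\|\ge100s$. Let $W(z;r,R)$ be the event that $\omega^{\mathcal U}\in\mathrm{Arm}(z;r,R)$ for some family $\mathcal U\subset\mathcal H$ of holes small for $z$. This event depends only on the variables at sites $x$ with $r/2<\|x-z\|<2R$.

Given a centre $z$ and a pair $(s,v)$, let $\rho$ be the largest power of $2$ not exceeding $\|v-z\|$, with $\rho=0$ if $v=z$. Put
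$$\mathrm{Piv}_z(s,v)=\{B_s(v)\in\mathcal H\}\cap W(v;128s,\rho/32).$$
The two events on the right are independent. The second is the sure event unless $\rho>4096s$, in which case we call the hole *tiny*.

*Step 1: the order of deletion.* Given a set of sites $F$, call $B_s(v)$ *inner* if $\mathrm{dist}(v,F)\le200s$, and *outer* otherwise. Outer holes miss $F$. To delete a family of holes, delete the outer ones first, and then the inner ones in increasing order of radius.

Suppose the inner hole $B_s(v)$ is about to be deleted. An already deleted hole $B_{s'}(v')$ with $s'>s$ is outer, so
$$\|v'-v\|>200(s'-s)\ge100s'.$$
It is therefore small for $v$. A hole with $s'\le s$ that is not small for $v$ lies in $B_{101s}(v)$. Hence, if the current configuration is in $\mathrm{Arm}(v;128s,\rho/32)$, then $\mathrm{Piv}_z(s,v)$ occurs.

*Step 2: rerouting.* Suppose that $\mathrm{Piv}_z(s,v)$ fails for this hole. Then the hole is tiny, and the current configuration has at most one crossing cluster in $\{128s\le\|x-v\|\le\rho/32\}$.

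An open path that enters $B_{\rho/32}(v)$, visits the hole and leaves again can be rerouted through that cluster. The resulting walk avoids the hole, and differs from the path only inside $B_{\rho/32}(v)$.

Since the hole is tiny and inner, there is $y\in F$ with $\|x-y\|<\|y-z\|/2$ for all $x\in B_{\rho/32}(v)$. So this box avoids $z$, and rerouting preserves winding numbers around $z$. Moreover, if $F\subset\{2r\le\|x-z\|\le R/2\}$, where $R=\infty$ is allowed, then the box lies in $\{r<\|x-z\|<R\}$.

*Step 3: four arms.* We claim that, for all $z$ and all powers of two $r,R$,
$$\mathbb P(W(z;r,R))\le C_*\pi_4(r,R). \tag{4}$$
This is clear if $R\le16r$. We use induction on $R$ and, for fixed $R$, downward induction on $r$.

Suppose that $\mathcal U$ realises $W(z;r,R)$, but $\omega\notin\mathrm{Arm}(z;2r,R/2)$. We may assume that every hole of $\mathcal U$ meets the annulus. Delete $\mathcal U$ as in Step 1, with $F=\{2r\le\|x-z\|\le R/2\}$.

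After the outer holes are deleted, $\mathrm{Arm}(z;r,R)$ fails. So it first appears on deleting some inner hole $B_s(v)$, which splits one crossing cluster into at least two. By Step 2, $\mathrm{Piv}_z(s,v)$ occurs.

This hole is small for $z$ and meets the annulus, so $\max(64,r/2)\le\rho\le R$. The events $W(z;r,\rho/4)$ and $W(z;8\rho,R)$ also occur. These two events and $\mathrm{Piv}_z(s,v)$ depend on disjoint sets of sites. The induction hypothesis, quasi-multiplicativity, (P3) and (3) give
$$\mathbb P(W(z;r,R))\le(C+CC_*^3\Delta)\,\pi_4(r,R).$$
This proves (4), if $C_*$ is chosen large and then $\Delta$ is small enough. Consequently
$$\sum_{s,v}\mathbb P(\mathrm{Piv}_z(s,v))\le C\Delta. \tag{5}$$

*Step 4: conclusion.* For (a), delete $\mathcal H$ with $F=A(2r,R/2)$. The deletion that destroys the last circuit in $A(r,R)$ is that of an inner hole. By Step 2 its event $\mathrm{Piv}_0$ occurs, and (5) applies.

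For (b), take $F=\{\|x\|\ge4r\}$ and delete only the holes that meet $F$. If a path from $B_r$ to infinity survives, its final part joins $B_{4r}$ to infinity in $\omega^{\mathcal H}$. Otherwise some event $\mathrm{Piv}_0$ occurs.

For (c), take $F$ to be all sites. Some $\mathrm{Piv}_z(s,v)$ occurs together with $\{z\leftrightarrow\infty\text{ in }\omega\}$. If the hole is not tiny, these two events are independent. If it is tiny, keep only the $\omega$-connections from $z$ to distance $\rho/2$ and from $B_{4\rho}(z)$ to infinity. They are independent of $\mathrm{Piv}_z(s,v)$. By RSW and FKG, their joint probability is at most $C\theta(t)$. Now use (5). ∎

## 4. The levels

Recall that $\zeta m_j^2h(m_{j-1})=1$. By (2), as long as the sequence increases,
$$(m_{j+1}/m_j)^2\ge c\,(m_j/m_{j-1})^b,\qquad m_{j+1}\le C\zeta^{-1/2}m_j^{1-b/2}.$$
So we can fix $c_0\in(0,1]$ such that, for small $\zeta$,
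$$m_{j+1}/m_j\ge e^{\sqrt\Lambda}\quad\text{and}\quad m_j\le\zeta^{-C}\qquad(0\le j\le k_*). \tag{6}$$
Also by (2),
$$\zeta m_j^2\,h(m_{j-1}/x)\le Cx^{2-b}\qquad(x\ge1). \tag{7}$$

A quantity is *negligible* if it is $O(\Lambda^{-A})$ for every $A$, uniformly in the level and the other parameters. Put $\Gamma=\exp(\Lambda^{1/4})$. For a *level* $1\le j\le k_*$ put
$$q_j=2m_j/\Gamma,\qquad T_j=t(m_{j-1}/\Lambda).$$
Note that $T_1=T$. In the definitions at level $j$, radii $r,R$ lie in $[m_j/\Lambda,\Lambda m_j]$, and scales $\ell,\ell'$ lie in $[m_{j-1}/\Lambda,\sqrt\Gamma\,m_{j-1}]$.

Let $\mathcal F_j$ be generated by the clocks in $A(m_j/\Gamma,\Gamma m_j)$, and $\mathcal F_0$ by those in $B_{2\Gamma}$. By (6), these $\sigma$-fields are independent.

We use three elementary properties of forests throughout.

- A fire at time $u$ lies in one cluster of $\omega_u$.
- A site of $D\cap\omega_t$ that has not burnt by time $t$ is occupied at time $t$.
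- Once a finite connected set is occupied, the next fire that meets it burns all of it. The set and all its neighbours are then vacant. This was already exploited in [BB].

### 4.1 Fires before $t_c$

Let $E_j$ be the union, over all ignitions $(u,v)\in[0,t_c]\times B_{\Gamma m_j}$, of the $\omega_u$-cluster of $v$. Define $E_j^\circ\subset E_j$ in the same way, using only the clocks in $A(m_j/\Gamma,\Gamma m_j)$. It is $\mathcal F_j$-measurable. The next lemma is a variant of the comparison in [BN1, §6].

**Lemma 5.** *For $t\in[t_c,T]$, the set $\omega_t\setminus E_j$ stochastically dominates a set $\omega^{\mathcal H}$ as in Section 3, with $n=\Gamma m_j$ and $\Delta$ negligible.*

*Proof.* Condition on the ignitions $(u_i,v_i)$, ordered so that $u_1>u_2>\cdots$. Take independent copies $\beta^0,\beta^1,\dots$ of the field of first birth times. At step $i$, explore the time-$u_i$ cluster of $v_i$ among the unread sites, together with its unread neighbours, reading values from $\beta^i$. Do nothing if $v_i$ has already been read. Finally, fill in the unread sites from $\beta^0$. The resulting field has the law of the first birth times.

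The $u_i$ decrease. So after step $i$, every read site born by time $u_i$ has all its neighbours read. Hence the read sites cover $E_j$.

Let the $i$-th hole be the smallest box $B_s(v_i)$, with $s$ a power of two, that contains the time-$u_i$ cluster of $v_i$ in $\beta^i$ and its neighbours. It covers the sites read at step $i$. After averaging over the ignitions, the holes at different centres are independent, and they are independent of $\beta^0$. This proves the domination.

Split the time interval at the points $t_c-\varepsilon(\ell)$, with $\ell\le R$ dyadic. Then (P3) and (2) give
$$\int_0^{t_c}\mathbb P(\omega_u\text{-arm of length }R)\,du\le Ch(R)+C\sum_{\ell}h(\ell)e^{-cR/\ell}\le Ch(R).$$
So we may take $\mu(s)=C\zeta h(s)$. By (2) and (6),
$$\Delta\le C\zeta n^2h(n)\log n\le C\Lambda\Gamma^2(m_j/m_{j+1})^2,$$
which is negligible. ∎

### 4.2 Barriers

A *barrier* of level $j$ in $A(r,R)$ is a nonempty set $S\subset(\omega_{t_c}\setminus E_j^\circ)\cap A(r,R)$ with two properties.

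1. Each component of $S$ contains a circuit. If $j\ge2$, then $S$ is a single circuit.
2. Every path crossing $A(r,R)$ has a site with no birth in $(t_c,T_j]$ that lies in $S$, or is adjacent to $S$, or is not in $\omega_{t_c}$.

Without recovery, a barrier is simply a circuit of $\omega_{t_c}\setminus E_j^\circ$ in $A(r,R)$. In both models, the existence of a barrier is an $\mathcal F_j$-event, and the following holds.

> **Sealing.** If all of $S$ burns at one time $\tau>t_c$, then no fire during $(\tau,T_j]$ crosses $A(r,R)$.

Indeed, the site in property 2 is vacant throughout $[\tau,T_j]$. Without recovery, the circuit itself stays vacant.

**Lemma 6.** *A barrier exists in $A(r,R)$ with probability at least $1-C(r/R)^c$.*

*Proof.* Since $r/R\ge\Lambda^{-2}$, negligible errors can be absorbed. Without recovery, the claim follows from RSW and Lemmas 4(a) and 5. Now allow recovery.

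*Case $j\ge2$.* Call a site *weak* if it and at least two of its neighbours have births in $(t_c,T_j]$. A circuit without weak sites has property 2. Indeed, a crossing path meets the circuit at a site that is not an endpoint of the path, and that site or one of its two neighbours on the path has no such birth.

The weak sites are independent of $\omega_{t_c}\setminus E_j$. Add a hole $B_1(x)$ for each weak $x\in B_{\Gamma m_j}$. The assumptions of Section 3 still hold. Write $\epsilon=\varepsilon(m_{j-1})$. By (1),
$$m_j/m_{j-1}\le m_j/m_1=h(m_{j-1})^{-1/2}\le C/\epsilon.$$
By (2), the new holes therefore increase $\Delta$ by at most
$$C\,\frac{\varepsilon(m_{j-1}/\Lambda)^3}{\varepsilon(\Gamma m_j)}\le C\Lambda^3\Gamma\epsilon^2\frac{m_j}{m_{j-1}}\le C\Lambda^3\Gamma\epsilon\le C\Lambda^3\Gamma\zeta^{b/2}.$$
This is negligible. RSW and Lemma 4(a) give the claim.

*Case $j=1$.* The sites with a birth in $(t_c,T]$ form a Bernoulli($\delta$) set independent of $\omega_{t_c}$. Apply (P2) in at least $c\log(R/r)-C$ well-separated annuli inside $A(r,R)$. With probability at least $1-C(r/R)^c$, one of them yields a set $S$ with properties 1 and 2.

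If this $S$ is empty, then $\omega_T$ does not cross $A(r,R)$, which has negligible probability. If $S$ meets $E_1^\circ$, then some ignition in $[0,t_c]\times B_{\Gamma m_1}$ hits a site with an $\omega_{t_c}$-arm of length $m_1/\Lambda$. This has probability at most $C\Gamma^2\pi_1(m_1/\Lambda)$, which is also negligible. ∎

### 4.3 Ignitions after $t_c$

Let $V_j(\ell)$ be the set of sites with an $\omega_{t(\ell)}$-arm of length $L=\Gamma m_{j-1}$. For an interval $J\subset(t_c,T_j]$, let
$$N_j(J,R,\ell)=\#\big\{\text{ignitions in }J\times\big(V_j(\ell)\cap A(q_j,R)\big)\big\}.$$
This count is $\mathcal F_j$-measurable. Let $\mathcal P$ be generated by all births and by the ignitions up to time $t_c$. Given $\mathcal P$, the counts are Poisson. They are conditionally independent for disjoint intervals or different levels.

Outside a $\mathcal P$-event of negligible probability,
$$\mathbb E[N_j(J,R,\ell)\mid\mathcal P]\asymp\zeta\,|J|\,R^2\pi_1(\ell). \tag{8}$$
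To see this, note that $|V_j(\ell)\cap A(q_j,R)|$ has mean $\asymp R^2\pi_1(\ell)$. Sites at distance more than $3L$ contribute independently. For any $x,y$, using arms in disjoint annuli, (P3) and quasi-multiplicativity give
$$\mathbb P(x,y\in V_j(\ell))\le C\pi_1(\|x-y\|\wedge\ell)\,\pi_1(\ell).$$
So the variance is at most $CR^2L^2\pi_1(\ell)^2$. As $L/R$ is negligible, Chebyshev's inequality gives (8).

In each proof below, fewer than $\Lambda$ deterministic values of $\ell$ are used per level. Let $\mathcal R$ be the event that the following hold for all $1\le j\le k_*$ and all these values.

- **(R1)** $\omega_{t_c}$ crosses neither $A(m_j/\Gamma,m_j/\Lambda)$ nor $A(\Lambda m_j,\Gamma m_j)$.
- **(R2)** For $j\ge2$, no ignition in $(t_c,T_j]\times B_{q_j}$ hits a site with an $\omega_{T_j}$-arm of length $m_{j-1}/\Lambda$. For $j=1$, there is no ignition in $[0,T]\times B_{q_1}$.
- **(R3)** Every site of $V_j(\ell)\cap B_{\Lambda m_j}$ with an ignition in $(t_c,T_j]$ is joined to infinity in $\omega_{t(\ell)}\setminus E_j$.

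**Lemma 7.** *$\mathbb P(\mathcal R^c)$ is negligible.*

*Proof.* At a given level, (R1) fails with probability at most $C(\Lambda/\Gamma)^b$. By a first moment and (7), (R2) fails with probability at most $C\Lambda^2/\Gamma^2$.

By (P3) and FKG, $\theta(t(\ell))\ge(1-Ce^{-c\sqrt\Gamma})\,\mathbb P(v\in V_j(\ell))$. A site joined to infinity in $\omega_{t(\ell)}\setminus E_j$ belongs to $V_j(\ell)$. So Lemmas 4(c) and 5 give
$$\mathbb P\big(v\in V_j(\ell),\ v\not\leftrightarrow\infty\text{ in }\omega_{t(\ell)}\setminus E_j\big)\le C\big(\Delta+e^{-c\sqrt\Gamma}\big)\pi_1(\ell).$$
This event is in $\mathcal P$, so it is independent of the ignitions after $t_c$. By (7), the expected number of ignitions violating (R3) is at most $C\Lambda^4(\Delta+e^{-c\sqrt\Gamma})$. A union bound finishes the proof. ∎

By (R1), the following holds on $\mathcal R$ in every forest:

> **(∗)** No site of $B_{\Lambda m_j}\setminus E_j$, and no site of $A(m_j/\Lambda,\Lambda m_j)\setminus E_j^\circ$, burns by time $t_c$.

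For $r<R$ and $\ell>\ell'$, define the $\mathcal F_j$-event
$$\mathrm{Sp}_j(r,R;\ell,\ell')=\big\{N_j\big((t_c,t(\ell)],R,\ell\big)=0\big\}\cap\big\{N_j\big((t(\ell),t(\ell')),r,\ell\big)\ge1\big\}.$$

**Lemma 8.** *Assume $\mathcal R$ and $\mathrm{Sp}_j(r,R;\ell,\ell')$. Let $\gamma$ be a circuit of $\omega_{t_c}\setminus E_j^\circ$ in $A(r,R)$. In every forest whose domain contains $\gamma$ and its interior:*

- (a) *no fire ignited in $(t_c,t(\ell)]\times B_R$ meets the $\omega_{t(\ell)}$-cluster of $\gamma$;*
- (b) *$\gamma$ burns during $(t_c,t(\ell'))$.*

*Proof.* (a) The ignition site of such a fire is joined to $\gamma$ in $\omega_{t(\ell)}$, so it lies in $V_j(\ell)$. This is excluded in $A(q_j,R)$ by $\mathrm{Sp}_j$, and in $B_{q_j}$ by (R2).

(b) By (∗), $\gamma$ is occupied at time $t_c$. Suppose it does not burn during $(t_c,t(\ell'))$. Some $v\in V_j(\ell)\cap B_r$ is ignited during $(t(\ell),t(\ell'))$. Follow the path from $v$ given by (R3) until it first hits $\gamma$, and call this piece $P$.

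By (∗), no site of $P$ burns by time $t_c$. A fire during $(t_c,t(\ell)]$ that meets $P$ avoids $\gamma$, so it is ignited inside $\gamma$. This is excluded by (a). Hence $P\cup\gamma$ is occupied at time $t(\ell)$. The next fire to meet this set burns all of it, and comes no later than the ignition at $v$. This is a contradiction. ∎

## 5. Upper bounds

For $0\le j<k_*$ and $1\le K\le\Lambda$, let
$$J_j(K)=[\,t(Km_j),\,t(m_j/K)\,].$$
Call a forest *$(j,K)$-quiet* if no fire ignited outside $B_{q_{j+1}}$ at a time in $J_j(K)$ meets $B_{Km_j}$.

The ignition site of such a fire would lie in $V_{j+1}(m_j/K)$. Together with sealing, this gives the following criterion.

> **(Q)** Suppose that a barrier of level $j$ in $A(r,R)$ burns all at once during $(t_c,t(Km_{j-1}))$, and that $N_j(J_{j-1}(K),R,m_{j-1}/K)=0$. Then the forest is $(j-1,K)$-quiet.

We first show that quietness passes inwards with a doubled parameter.

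**Lemma 9.** *There are constants $K_1,C_1,c_1>0$ and, for $0\le j<k_*$ and $K_1\le K\le\Lambda/2$, events $G_j(K)\in\mathcal F_j$ with*
$$\mathbb P(G_j(K)^c)\le C_1K^{-c_1}$$
*and the following property. On $\mathcal R\cap G_j(K)$, consider any $(j,K)$-quiet forest with $D\supset B_{Km_j}$. If $j\ge1$, it is $(j-1,2K)$-quiet. If $j=0$, the origin does not burn by time $T$.*

*Proof.* Let $G_0(K)$ be the event that $0$ has no $\omega_{t(K)}$-arm of length $\Gamma$. It fails with probability at most $C\pi_1(K)$. By (R2), a fire containing $0$ by time $T$ is ignited outside $B_{q_1}$. Before time $t(K)$ this is excluded by $G_0(K)$. During $[t(K),T]$ it is excluded by quietness.

Now let $j\ge1$, $m=m_j$ and $\eta=b^2/12$. Put $\ell'=2Km_{j-1}$. Let $\ell$ be the smallest number $2^im_{j-1}$, $i\ge0$, with $h(\ell)\le K^{-2-\eta}h(m_{j-1})$. By (2),
$$\zeta m^2h(\ell)\asymp K^{-2-\eta},\qquad cK^{1+b/2}\le\ell/m_{j-1}\le CK^{3/b}. \tag{9}$$
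So $\ell$ is in the allowed range, and $\ell\ge2\ell'$ if $K_1$ is large. Let $G_j(K)$ be the intersection of the following events.

- **(G1)** $\omega_{t(Km)}$ does not cross $A(K^{1-\eta}m,Km)$.
- **(G2)** $\omega_{t_c}\setminus E_j^\circ$ has a circuit $\gamma$ in $A(K^{1-2\eta}m,K^{1-\eta}m)$, and there is a barrier $S$ in $A(K^{\eta-1}m,K^{2\eta-1}m)$.
- **(G3)** $\omega_{t(m/K)}\setminus E_j^\circ$ crosses $A(K^{\eta-1}m,K^{1-\eta}m)$.
- **(G4)** $\mathrm{Sp}_j(K^{1-2\eta}m,Km;\ell,\ell')$ holds.
- **(G5)** $N_j\big(J_{j-1}(2K),\,K^{2\eta-1}m,\,m_{j-1}/(2K)\big)=0$.

*Probability.* Since $K\le\Lambda$, negligible errors can be absorbed. Events (G1) and (G2) fail with probability at most $CK^{-c}$, by (P3) and Lemma 6. The same holds for (G3), by (P3) and Lemmas 4(b) and 5.

By (8) and (9), the first count in (G4) has conditional mean at most $CK^{-\eta}$. The second has conditional mean at least
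$$c\,\zeta K^{2-4\eta}m^2\pi_1(\ell)\varepsilon(\ell')\ge cK^{-5\eta}\frac{\varepsilon(\ell')}{\varepsilon(\ell)}\ge cK^{-5\eta+b^2/2}=cK^\eta.$$
By (7), the count in (G5) has conditional mean at most $CK^{4\eta-b}\le CK^{-\eta}$. This proves the probability bound.

*Implication.* Take a minimal crossing in (G3) and remove its endpoints. Let $Z$ be its union with $\gamma$ and $S$. Then $Z$ is a connected subset of $\omega_{t(m/K)}\cap B_{K^{1-\eta}m}$. We check that no fire meets $Z$ by time $t(m/K)$.

- Up to time $t_c$, use (∗).
- A later fire ignited in $B_{q_{j+1}}$ is excluded by (R2) at level $j+1$, since its ignition site would be joined to $\gamma$ in $\omega_{T_{j+1}}$.
- A fire ignited outside $B_{q_{j+1}}$ is excluded by (G1) before time $t(Km)$, and by quietness from then on.

So $Z$ is occupied at time $t(m/K)$. By Lemma 8(b), $\gamma$ burns before time $t(2Km_{j-1})$. Hence all of $Z$, including $S$, burns at once before that time. Now (G5) and (Q) apply. ∎

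Next, quietness can be created with no assumption on what happens outside. Put $\lambda=2^{-c_1}$. Fix $K_0\ge K_1$ so large that
$$\lambda+C_1K_0^{-c_1}/\lambda\le(1+\lambda)/2, \tag{10}$$
and that a barrier exists in $A(m_j,K_0m_j)$ with probability at least $1/2$.

**Lemma 10.** *There are $p_0>0$ and, for $2\le j<k_*$, events $H_j\in\mathcal F_j$ with $\mathbb P(H_j)\ge p_0$ and the following property. On $\mathcal R\cap H_j$, every forest with $D\supset B_{K_0m_j}$ is $(j-1,K_0)$-quiet.*

*Proof.* Let $H_j$ be the event that there is a barrier in $A(m_j,K_0m_j)$, that
$$\mathrm{Sp}_j(m_j,K_0m_j;2K_0m_{j-1},K_0m_{j-1})$$
holds, and that $N_j(J_{j-1}(K_0),K_0m_j,m_{j-1}/K_0)=0$.

The barrier event is in $\mathcal P$. The three counts concern disjoint time intervals. By (8), their conditional means lie between positive constants depending only on $K_0$. Hence $\mathbb P(H_j)\ge p_0$.

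The barrier is a circuit. By Lemma 8(b) it burns, all at once, before time $t(K_0m_{j-1})$. Apply (Q). ∎

**Proof of Theorem 1(A).** Put $H_0=H_1=\emptyset$ and $X_{k-1}=0$. For $j=k-1,\dots,0$ define
$$X_{j-1}=\begin{cases}\mathbf 1_{H_j}&\text{if }X_j=0,\\ (i+1)\,\mathbf 1_{G_j(2^{i-1}K_0)}&\text{if }X_j=i\ge1.\end{cases}$$
All parameters used are at most $2^{k_*}K_0\le\Lambda/2$.

On $\mathcal R$, consider any forest with $D\supset B_{m_k}$. By Lemmas 9 and 10 and induction, $X_j=i\ge1$ with $j\ge0$ implies that the forest is $(j,2^{i-1}K_0)$-quiet. Therefore $X_{-1}\ge1$ implies that the origin does not burn by time $T$.

The variable $X_j$ is determined by the levels above $j$, so it is independent of $\mathcal F_j$. For $i\ge1$, (10) gives
$$\mathbb E[\lambda^{X_{j-1}}\mid X_j=i]\le\lambda^{i+1}+C_1K_0^{-c_1}\lambda^{i-1}\le\tfrac{1+\lambda}2\,\lambda^i.$$
For $i=0$, this expectation is at most $1-p_0(1-\lambda)$ if $j\ge2$, and equals $1$ if $j\le1$. Hence
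$$\mathbb P(X_{-1}=0)\le\mathbb E\lambda^{X_{-1}}\le Ce^{-ck}.$$
Since $k\le c_0\log\Lambda$, the negligible term $\mathbb P(\mathcal R^c)$ is absorbed. ∎

**Proof of Theorem 1(B).** Replace $K$ by $\min(K,\Lambda^{1/4})$, which only enlarges the class of domains. We may assume $K\ge K_1$. Note that $2^kK\le\Lambda/2$.

If $N_{k+1}(J_k(K),m_{k+1}/K,m_k/K)=0$, then every forest with $D\subset B_{m_{k+1}/K}$ is $(k,K)$-quiet. By (7) and (8), this condition fails with probability at most $CK^{-b}$.

Now apply Lemma 9 successively, with the events $G_{k-i}(2^iK)$ for $0\le i\le k$. The total failure probability is at most
$$\mathbb P(\mathcal R^c)+CK^{-b}+\sum_{i\ge0}C_1(2^iK)^{-c_1}\le CK^{-c}. \qquad ∎$$

## 6. The lower bound

**Proof of Theorem 1(C).** We may increase $K$, since this only strengthens the claim. For $2\le j\le k$, put $\ell_j=2m_{j-1}$ and $\ell'_j=m_{j-1}$. Define constants $\ell_1>\ell_1'\ge1$ by $t(\ell_1)=t'$ and $t(\ell'_1)=t''$.

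Let $\mathcal E\in\mathcal P$ be the event that all of the following hold.

- For $1\le j\le k$, the set $\omega_{t_c}\setminus E_j^\circ$ has a circuit $\gamma_j$ in $A(m_j/K^2,m_j/K)$.
- For $1\le j<k$, there is a barrier $S_j$ in $A(\sqrt K\,m_j,Km_j)$, and $\omega_{t(m_j)}$ does not cross $A(m_j/K,m_j)$.
- For $1\le j\le k$, there is an infinite path $P_j$ in $\omega_{t(\ell_j)}\setminus E_j$. It starts in $B_{\sqrt K m_{j-1}}$ if $j\ge2$, and at the origin if $j=1$.

By (P3) and Lemmas 4–6,
$$\mathbb P(\mathcal E)\ge\theta(t')-CkK^{-c}-o(1).$$
Fix $K$ so large that this is at least $\theta(t')/2$ for small $\zeta$.

Given $\mathcal P$, the events $\mathrm{Sp}_j(m_j/K^2,Km_j;\ell_j,\ell_j')$, $1\le j\le k$, involve $2k$ independent Poisson counts. By (8), their means are bounded away from $0$ and $\infty$. So these events, $\mathcal E$ and $\mathcal R$ all occur with probability bounded away from zero. Assume that they do, and let $B_{m_k/K}\subset D\subset B_{Km_k}$.

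We prove by downward induction on $j$ the statement

> **(I$_j$)** Up to time $T_j$, every fire meeting $B_{m_j/K}$ is ignited in $B_{Km_j}$.

It holds for $j=k$ because $D\subset B_{Km_k}$.

Assume (I$_j$). Let $Z$ be the union of $\gamma_j$, the part of $P_j$ up to its first visit to $\gamma_j$, and, if $j\ge2$, the barrier $S_{j-1}$. This is a connected subset of $\omega_{t(\ell_j)}\cap B_{m_j/K}$.

No site of $Z$ burns by time $t_c$, by (∗). None burns during $(t_c,t(\ell_j)]$, by (I$_j$) and Lemma 8(a). By Lemma 8(b), all of $Z$ therefore burns at one time in $(t(\ell_j),t(\ell'_j))$.

If $j=1$, this says that the origin burns during $(t',t'')$, as required.

If $j\ge2$, then $S_{j-1}$ burns before time $t(m_{j-1})$. Up to that time, a fire meeting $B_{m_{j-1}/K}$ stays in $B_{m_{j-1}}$, by the second condition of $\mathcal E$. From then until $T_{j-1}$, such a fire stays in $B_{Km_{j-1}}$, by sealing. This proves (I$_{j-1}$). ∎

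**Proof of Corollary 2.** The first claim is (A) with $k=k_*$, together with (6).

Suppose that $|\log(M/m_k)|\to\infty$ for every $k\ge1$. Every sequence $\zeta\to0$ has a subsequence along which each ratio $M/m_k$ tends to $0$ or to $\infty$. There are three cases.

- If all these ratios tend to $\infty$, use (A) and let $k\to\infty$.
- If $M/m_1\to0$, then with probability tending to $1$ there is no ignition in $[0,T]\times B_M$.
- Otherwise $m_k\ll M\ll m_{k+1}$ for some $k\ge1$, and (B) applies.

Conversely, if the condition fails, then $M\asymp m_k$ for some $k\ge1$ along a sequence $\zeta\to0$. By (C), the burning probability stays bounded away from zero along that sequence. ∎
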